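# The φ⁴ field in three-dimensional anti-de Sitter space and its conformal boundary limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the weakly coupled φ⁴ model on three-dimensional Euclidean anti-de Sitter space, with all cutoffs removed. The measure is reflection positive and invariant under all isometries. For almost every value of the renormalized scaling dimension, the rescaled correlation functions converge at the conformal boundary. Their limits are reflection positive, covariant under the global conformal group of the plane, and not Gaussian. The construction rests on a ferromagnetic regularization which samples the exact propagator at finitely many points.

## 1. Introduction

A quantum field in anti-de Sitter (AdS) space is expected to induce a conformal field on the boundary. Bertola, Bros, Moschella and Schaeffer showed that this is so whenever the bulk theory and suitable boundary limits exist [2]. For free fields both can be written down explicitly. For interacting fields the question has been studied in perturbation theory [11], and the quartic model in $\mathrm{AdS}_3$ is a standard test case, for which loop computations continue to appear [7, 21].

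The non-perturbative problem was formulated by Gottschalk and Thaler [14]. They obtained reflection positive boundary functionals in the presence of a volume cutoff, and of an ultraviolet cutoff above two dimensions, leaving their removal open. Their later results are negative: the generating functional, normalized as for the free field, degenerates in the cases they could treat [15]. The $\varphi^4_3$ measure itself is known in flat space [5, 12] and on closed manifolds [1]. To our knowledge it has not been constructed on $\mathrm{AdS}_3$.

In this paper we construct it at weak coupling and positive mass (Theorem 4.4), and we prove that it has an interacting conformal boundary limit (Theorems 4.6 and 4.7). The second statement holds for Lebesgue almost every value of the scaling dimension. We do not prove that the exceptional set is empty. There is no conflict with [15], since we consider correlation functions at separated points and rescale them with the renormalized dimension.

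Dappiaggi and Ferreira [9] describe the free field on a half-space through its exact two-point function, which contains a reflected contribution besides the direct one. They then define Wick products globally, keeping both contributions. We also work with the exact kernel, and let it define the regularization. We evaluate the propagator on a finite set of points and replace its diagonal by a large constant. The resulting Gaussian vector turns out to be ferromagnetic, wherever the points are placed.

This removes the main obstacle. Correlation inequalities give an efficient construction of $\varphi^4_3$ on a cubic lattice [5], but that method yields neither uniqueness of the limit nor rotation invariance. Here conformal covariance requires the full isometry group. Since any two sufficiently separated samples belong to one ferromagnetic system, we can move the interaction from one to the other and estimate the change.

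Several ingredients are borrowed. The bound on the two-point function follows Brydges, Fröhlich and Sokal [5]. Their skeleton inequalities [4] were extended to higher orders in [3]. The bounds we need come from the random walk representation [4, 6] and from the results on Ursell functions in [8, 19]. Bounding a spectral weight by the derivative of the gap is an idea of Glimm and Jaffe [13], see also [17].

The paper is arranged as follows. Section 2 fixes the geometry and the propagator. Section 3 introduces the sampled model and the inequalities it obeys. Section 4 contains the main results: uniform bounds in 4.1, the removal of the cutoffs in 4.2, the scaling dimension in 4.3 and the boundary limit in 4.4. Section 5 lists open questions.

## 2. Anti-de Sitter space and its propagator

Euclidean $\mathrm{AdS}_3$ is the half-space $\mathbb H=\{p=(x,z):x\in\mathbb R^2,\ z>0\}$ with metric $z^{-2}(dx^2+dz^2)$. Integrals refer to its volume measure. The distance $\rho$ between $p$ and $q=(x',z')$ satisfies
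$$\cosh\rho(p,q)=1+\frac{|p-q|^2}{2zz'}.\tag{2.1}$$
We write $o=(0,1)$ and $\rho(p)=\rho(o,p)$. A **mirror** is a vertical plane or a hemisphere centred on $\{z=0\}$. Reflections in mirrors generate the isometry group, which acts on the boundary by Möbius transformations.

Fix $m>0$ and set $\nu=\sqrt{1+m^2}$ and $\Delta_0=1+\nu>2$. The kernel of $(-\nabla^2+m^2)^{-1}$ is
$$C(p,q)=\frac{e^{-\nu\rho}}{4\pi\sinh\rho}=\frac{zz'}{2\pi r\bar r}\Big(\frac{\bar r-r}{\bar r+r}\Big)^{\nu},$$
where $r$ and $\bar r$ are the Euclidean distances from $p$ to $q$ and to its image $(x',-z')$. This is the Euclidean form of the Dirichlet ground state of [9]. The Gaussian field $\psi$ with covariance $C$ is reflection positive with respect to every mirror [14, 16].

Fix $a$ with $\max(2,\Delta_0/2)<a<\Delta_0$. For small $\varepsilon>0$ put
$$\ell=1+(\rho+\varepsilon)^{-1},\qquad \Gamma=\ell\,e^{-a\rho},\qquad L=\log(1/\varepsilon).$$
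We write $F\lesssim F'$ if $|F|\le cF'$, and $F\preceq F'$ if $|F|\le cL^kF'$. The constants $c,k$ never depend on $\varepsilon$ or on the point sets used below.

**Lemma 2.1.** *Let $0\le\alpha,\beta<3$ and $b>b'>1$. Let $\gamma\ge\max(0,\alpha+\beta-3)$, with $\gamma>0$ if $\alpha+\beta=3$. Then*
$$(\ell^\alpha e^{-b\rho})*(\ell^\beta e^{-b'\rho})\lesssim\ell^\gamma e^{-b'\rho}.\tag{2.2}$$
*Moreover, for all $p,q,s,s'\in\mathbb H$,*
$$\int\Gamma(p,v)\Gamma(v,q)\Gamma(v,s)\Gamma(v,s')\,dv\lesssim L\,\Gamma(p,q).\tag{2.3}$$

*Proof.* The local singularities in (2.2) are estimated as in $\mathbb R^3$. The mean of $(\cosh\rho(\cdot,q))^{-b'}$ over the sphere of radius $t$ about $p$ is an elementary integral, which is $\lesssim e^{-b'\rho(p,q)}e^{(b'-2)t}$. The sphere has area $\lesssim e^{2t}$, and $b>b'$. This gives (2.2).

One of $\rho(p,v)$ and $\rho(v,q)$ is at least $\rho(p,q)/2$. Hence
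$$\Gamma(p,v)\Gamma(v,q)\lesssim\Gamma(p,q)\big(\ell(p,v)+\ell(v,q)\big).$$
Now (2.3) follows from Hölder's inequality, since $\ell\lesssim1+\Gamma$, $\int\Gamma^2\lesssim1$ and $\int\Gamma^3\lesssim L$. ∎

## 3. The scalar field on a finite sample

### 3.1. The sampled propagator

The next lemma is the basis of the construction. Its proof uses the classical link between maximum principles and inverse M-matrices, see [10].

**Lemma 3.1.** *There is $c_*>1$, depending only on $m$, with the following property. Let $X\subset\mathbb H$ be finite, with mutual distances at least $3\eta$, where $\eta\le1$. Let $K_{uv}=C(u,v)$ for $u\neq v$, and let $K_{uu}\ge c_*C(\eta)$. Then $K$ is positive definite, and $(K^{-1})_{uv}\le0$ for $u\ne v$.*

*Proof.* By a solution we mean a solution of $(-\nabla^2+m^2)h=0$. The regular radial solution $j(\rho)=\sinh(\nu\rho)/(\nu\sinh\rho)$ is increasing, with $j(0)=1$. Let $\tau_u$ be the uniform measure of mass $1/j(\eta)$ on the sphere of radius $\eta$ about $u$. By the mean value property, $C\tau_u=C(\cdot,u)$ outside this sphere, and
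$$K_{uv}=(\tau_u,C\tau_v)+d_u\delta_{uv},\qquad d_u=K_{uu}-C(\eta)/j(\eta)>0.\tag{3.1}$$
Thus $K$ is positive definite.

Fix $v$, and let $q=-K^{-1}e_v$, so that $Kq\le0$. We claim that $\Phi=\sum_uq_uC\tau_u$ is non-positive. The function $\Phi$ is continuous, vanishes at infinity, and is a subsolution away from the spheres with $q_u>0$. If its maximum $M$ were positive, it would therefore be attained at a point $y$ of such a sphere, say the one about $u$.

In the ball of radius $2\eta$ about $u$, the function $h=\Phi-q_uC\tau_u$ is a solution. So is
$$H=\big(M-q_uC(2\eta)\big)\frac{j(\rho(\cdot,u))}{j(2\eta)}-h.$$
We have $H\ge0$ on the boundary of the ball, hence inside. Since $h(y)=M-q_uC(\eta)$, we also have $H(y)\le q_uC(\eta)$. Harnack's inequality gives $H(u)\le c_Hq_uC(\eta)$, with $c_H$ depending only on $m$. Therefore $h(u)>-(1+c_H)q_uC(\eta)$. With $c_*=1+c_H$ we obtain $(Kq)_u=h(u)+K_{uu}q_u>0$, a contradiction.

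For $u\ne v$, (3.1) now gives $d_uq_u=-\int\Phi\,d\tau_u\ge0$. ∎

**Definition 3.2.** A **sample of mesh $\varepsilon$** is a finite set $X$ with mutual distances at least $\varepsilon$, together with disjoint measurable cells $Q_u\subset B(u,4\varepsilon)$, $u\in X$, which cover $B(o,1/\varepsilon)$. Its weights are $w_u=\operatorname{vol}Q_u$. Its covariance $K$ has off-diagonal entries $C(u,v)$ and diagonal entries $D_\varepsilon=c_*C(\varepsilon/100)$.

For $\lambda>0$ and $\sigma\in\mathbb R$, let $\mu_X$ be the probability measure on $\mathbb R^X$ proportional to $\exp(-\frac12\phi\cdot K^{-1}\phi-V)\,d\phi$, where
$$V=\sum_uw_u\Big(\lambda:\!\phi_u^4\!:+\tfrac12(\sigma+96\lambda^2b_u):\!\phi_u^2\!:\Big),\qquad b_u=\sum_vw_vK_{uv}^3.\tag{3.2}$$
Wick ordering is with respect to $K$. The term $b_u\lesssim L$ is the usual second-order mass counterterm. We set $\phi(f)=\sum_uf_u\phi_u$ with $f_u=\int_{Q_u}f$. Joint cumulants are denoted by $U$, and $G(u,v)=U(u,v)$. Cumulants of odd order vanish.

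**Remark 3.3.** To compare samples we need a wider class. A **configuration** is a finite set with mutual distances at least $\varepsilon/16$, weights $0\le w_u\le\operatorname{vol}B(o,4\varepsilon)$, and diagonal entries in $[D_\varepsilon,D_{\varepsilon/2}]$. Lemma 3.1 and formula (3.2) apply to it. Points of zero weight do not affect the law of the other spins.

For kernels on a configuration we write $(F\circ F')(p,q)=\sum_vw_vF(p,v)F'(v,q)$. Such sums are bounded by the corresponding integrals, so that Lemma 2.1 applies to them. The formula for $C$ gives $K\lesssim\ell e^{-\Delta_0\rho}$ and, for $\rho(x,x')\le1$,
$$K_{xv}-K_{x'v}\lesssim\rho(x,x')\,\ell(x,v)\,\ell(x',v)\,e^{-\Delta_0\rho(x,v)}.\tag{3.3}$$
This includes the cases $v=x$ and $v=x'$.

### 3.2. Correlation inequalities

By Lemma 3.1, $\mu_X$ is a ferromagnetic φ⁴ system with site-dependent coefficients. We use the following known facts. Those stated in the literature for Ising spins carry over by the approximation of [20], and sites of zero weight are included by continuity.

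**(I1)** Moments are non-negative, and they are bounded by the sum over pairings of products of $G$ [18].

**(I2)** One has $(-1)^{k-1}U(x_1,\dots,x_{2k})\ge0$ [19]. This quantity does not decrease when a pair coupling is increased [8]. In particular it does not increase when a term $\frac12\mu\phi_v^2$, $\mu\ge0$, is added to $V$, since this lowers the couplings within one Ising block.

**(I3)** The first two skeleton inequalities hold [4]:
$$0\le U(x_1,\dots,x_4)+24\lambda\sum_vw_v\prod_iG(x_i,v)\le c\lambda^2\sum_{\{ij|kl\}}\sum_{v,v'}w_vw_{v'}G(x_i,v)G(x_j,v)G(v,v')^2G(v',x_k)G(v',x_l).$$
Here $c$ is universal, and the outer sum runs over the three pairings.

**(I4)** There are positive measures $\Omega_{xy}$ on $[0,\infty)^X$ such that, for polynomials $F$,
$$\langle\phi_xF\rangle=\sum_y\int d\Omega_{xy}(t)\,\langle\partial_yF\rangle_t,$$
where $\langle\cdot\rangle_t$ is obtained by adding $4\lambda\sum_vw_vt_v\phi_v^2$ to $V$. The path-splitting lemma and Griffiths' inequality give [4, 6]
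$$\int d\Omega_{xy}\,t_{v_1}\cdots t_{v_k}\le\sum_{\pi\in S_k}G(x,v_{\pi1})G(v_{\pi1},v_{\pi2})\cdots G(v_{\pi k},y).$$

We record one consequence. If $\frac12\mu\phi_v^2$ is added to $V$ and $B$ is an even family of sites, then
$$\partial_\mu U(B)=-\tfrac12U(B,v,v)-\tfrac12\sum_{B'\sqcup B''=B}U(B',v)U(B'',v).$$
By (I2), the first term and the sum have opposite signs, and
$$0\le-\partial_\mu|U(B)|\le\tfrac12\sum_{B'\sqcup B''=B}|U(B',v)|\,|U(B'',v)|.\tag{3.4}$$

## 4. The interacting field in AdS

### 4.1. Uniform bounds

**Proposition 4.1.** *If $\lambda+|\sigma|$ is small enough, then for every configuration $E=G-K$ satisfies*
$$E\lesssim(\lambda+|\sigma|)e^{-a\rho},\qquad E+\sigma K\circ G\lesssim\lambda e^{-a\rho}.$$

*Proof.* Write $V'_u=\partial V/\partial\phi_u$. Gaussian integration by parts gives
$$E(p,q)=-\sum_uK_{pu}\langle V'_u\phi_q\rangle,\qquad \langle:\!\phi_u^3\!:\phi_q\rangle=3E(u,u)G(u,q)+U(u,u,u,q).$$
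By (I3),
$$E+\sigma K\circ G=-T\circ G+R,\qquad |R|\lesssim\lambda^3K\circ\big(G\cdot(G^2\circ G^2)\big)\circ G,$$
where powers of kernels are taken entrywise and
$$T(p,y)=12\lambda K_{py}E(y,y)+96\lambda^2\sum_xw_x(K_{py}-K_{px})K_{xy}^3-96\lambda^2\big(K\circ(G^3-K^3)\big)(p,y).$$

Suppose that $|E|\le e^{-a\rho}$, so that $G\lesssim\Gamma$. By (2.2), both $G^3-K^3$ and $G\cdot(G^2\circ G^2)$ are $\lesssim\ell^2e^{-2a\rho}$. Since $2a>\Delta_0$, their compositions with $K$ are $\lesssim\ell e^{-\Delta_0\rho}$. In the middle term of $T$ we use (3.3) when $\rho(x,y)\le1$, and (2.2) otherwise. That sum is $\lesssim\ell^{3/2}e^{-\Delta_0\rho}$.

Finally, $(\ell^{3/2}e^{-\Delta_0\rho})\circ\Gamma\lesssim e^{-a\rho}$ by (2.2). Both asserted bounds follow, and for small parameters they imply $|E|\le\frac12e^{-a\rho}$.

The number $\max|E|e^{a\rho}$ is continuous along the segment from $(0,0)$ to $(\lambda,\sigma)$, and it vanishes at the origin. It cannot take values in $(\frac12,1]$, so it never exceeds $\frac12$. ∎

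From now on $\lambda+|\sigma|$ is as small as this proposition requires. For the higher cumulants we can afford to lose powers of $L$.

**Proposition 4.2.** *For each $n\ge2$ and all sites $x_1,\dots,x_n$, not necessarily distinct,*
$$U(x_1,\dots,x_n)\preceq\Gamma(x_1,x_2).$$

*Proof.* We use induction on $n$, starting from Proposition 4.1. Let $\mathcal W(h)=\log\langle e^{h\cdot\phi}\rangle$. As formal series, (I4) reads
$$\partial_x\mathcal W=\sum_yh_y\int d\Omega_{xy}\,e^{\mathcal W_t-\mathcal W}.$$
Comparing coefficients,
$$U(x_1,\dots,x_n)=\sum_{j=2}^n\int d\Omega_{x_1x_j}\sum_{\mathcal P}\prod_{B\in\mathcal P}\big(U_t(B)-U(B)\big),$$
where $\mathcal P$ runs over the partitions of the remaining $n-2$ sites. By (3.4) and (I2),
$$|U_t(B)-U(B)|\le4\lambda\sum_vw_vt_v\sum_{B'\sqcup B''=B}|U(B',v)||U(B'',v)|.$$

The moment bound in (I4) now majorizes $|U|$ by finitely many chains of factors $G$, running from $x_1$ to $x_j$ through summed vertices. Each vertex $v$ carries two cumulants of order less than $n$. By induction, each of these is $\preceq\Gamma(v,s)$, where $s$ is any one of its other arguments.

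Inequality (2.3) removes a vertex from the chain at the cost of a factor $L$. If $j=2$, we remove all vertices. Otherwise $x_2$ belongs to a cumulant attached to some vertex $v$. We choose $s=x_2$ there, remove the other vertices, and apply (2.3) to $v$ with $p=x_1$ and $q=x_2$. ∎

### 4.2. Removal of the cutoffs

**Proposition 4.3.** *Let $0<\alpha<1-2/a$. Let $X,X'$ be samples of meshes $\varepsilon$ and $\varepsilon'\in[\varepsilon/2,\varepsilon]$. For bounded functions $f_i$ supported in a fixed ball,*
$$U^X(f_1,\dots,f_n)-U^{X'}(f_1,\dots,f_n)\lesssim\varepsilon^\alpha\prod_i\|f_i\|_\infty.$$

*Proof.* We may assume $\|f_i\|_\infty\le1$. The proof has five steps.

*1. The interpolation.* For $u'\in X'$, consider two opposite points at distance $\varepsilon'/4$ from $u'$. At least one of them has distance $\ge\varepsilon'/8$ from $X$, because $X$ is $\varepsilon$-separated. Move $u'$ there, keeping its cell and its variance, and call the resulting set $X''$. Both $X\cup X''$ and $X'\cup X''$ carry configurations. We compare $X$ with $X''$. The comparison of $X'$ with $X''$ is identical.

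On $X\cup X''$, interpolate the weights $w_u$ and the coefficients $f_{i,u}$ linearly in $t\in[0,1]$, from those of $X$ to those of $X''$. The covariance $K$ stays fixed. Let $[Y]$ denote the joint cumulant of $\phi(f_1),\dots,\phi(f_n)$ and the single variable $Y$. Then
$$\frac{d}{dt}U(f_1,\dots,f_n)=\sum_iU(f_1,\dots,\dot f_i,\dots,f_n)-\sum_u\dot w_u[O_u],\tag{4.1}$$
where, taking into account the variation of $b$,
$$O_u=\lambda:\!\phi_u^4\!:+\tfrac\sigma2:\!\phi_u^2\!:+48\lambda^2\sum_vw_vK_{uv}^3\big(:\!\phi_u^2\!:+:\!\phi_v^2\!:\big).$$
All estimates below are uniform in $t$.

*2. Composite fields.* Let $M$ and $M'$ be Wick monomials. By the moment–cumulant formula, $[MM']$ is a sum over partitions of the legs of $M$, the legs of $M'$ and the $f_i$. Every block must contain a leg of $M$ or $M'$, and it contributes its cumulant. The only effect of Wick ordering is that a block consisting of two legs of the same monomial contributes $E$ instead of $G$.

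Propositions 4.1 and 4.2 bound the blocks as follows.

- A block containing some $f_i$ and a leg at $x$ is $\preceq e^{-a\rho(x)}$. At least one such block is present.
- A block without any $f_i$, joining a leg $x$ of $M$ to a leg $v$ of $M'$, is $\preceq\Gamma(x,v)$. We call it a *bridge*.
- The factors $E$ are bounded.

In the products considered below there are no other blocks. Set $\Xi(x,y)=[:\!\phi_x\phi_y\!:]$. Taking $M'=1$, we get
$$\Xi(x,y)\preceq1,\qquad[O_u]\preceq e^{-a\rho(u)}.\tag{4.2}$$
The same argument gives $[M]\preceq1$ for $\deg M\le3$, also when only a non-empty subfamily of the $f_i$ is used.

If one of $M,M'$ is linear, there is at most one bridge. Hence $[\phi_yV'_v]\preceq w_v\ell(y,v)$.

Suppose now that $M=\;:\!\phi_{x_1}\phi_{x_2}\phi_{x_3}\!:$ with $\rho(x_i,u)\lesssim\varepsilon$, and that $M'=\;:\!\phi_v^3\!:$. Two bridges can occur only if both are pairs, since the $f_i$ need a leg to attach to. The remaining blocks then add up to $\Xi(x_j,v)$. Replacing $G$ by $K$ in the two bridges, we find
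$$[M:\!\phi_v^3\!:]-6\sum_{j=1}^3\Xi(x_j,v)\prod_{k\ne j}K_{x_kv}\preceq\ell(u,v),\qquad[M\phi_v]\preceq\ell(u,v).\tag{4.3}$$

*3. Dependence on a point.* Integrate by parts in the measure with source $\sum s_i\phi(f_i)$, and differentiate in the $s_i$. For any polynomial $Y$ this gives
$$[:\!(\phi_x-\phi_{x'})Y\!:]=\sum_v(K_{xv}-K_{x'v})\Big(\sum_if_{i,v}[:\!Y\!:]_i-[:\!Y\!:V'_v]\Big),\tag{4.4}$$
where $[\,\cdot\,]_i$ omits $f_i$. Take $Y=1$ and $Y=\phi_y$. By (3.3) and step 2, the functions $U(x,f_2,\dots,f_n)$ and $\Xi(x,y)$ are Lipschitz in each point, with constant $\preceq1$. In particular,
$$\Xi(x,y)-\Xi(u,u)\preceq\ell(u,v)^{-1}\qquad\text{if }\rho(x,u),\ \rho(y,u)\lesssim\rho(u,v)+\varepsilon.\tag{4.5}$$

*4. The cancellation.* Let $\rho(u,u')\lesssim\varepsilon$. Apply (4.4) with $x=u$, $x'=u'$ and $Y=\sum_{i=0}^3\phi_u^i\phi_{u'}^{3-i}$. Its left side is then $[:\!\phi_u^4\!:-:\!\phi_{u'}^4\!:]$. By (3.3),
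$$\sum_vw_v|K_{uv}-K_{u'v}|\,\ell(u,v)\preceq\varepsilon.$$
So only the explicit term of (4.3) matters, and by (4.5) we may replace $\Xi(x_j,v)$ in it by $\Xi(u,u)$.

Summed over $j$ and over the four monomials of $Y$, the products of two factors $K$ give $4(K_{uv}^2+K_{uv}K_{u'v}+K_{u'v}^2)$. Multiplication by $K_{uv}-K_{u'v}$ turns this into $4(K_{uv}^3-K_{u'v}^3)$. Hence
$$[:\!\phi_u^4\!:-:\!\phi_{u'}^4\!:]+96\lambda(b_u-b_{u'})\,\Xi(u,u)\preceq\varepsilon.$$

On the other hand, $K_{uv}^3-K_{u'v}^3\lesssim\varepsilon\ell^4e^{-3\Delta_0\rho}$. By (4.5), the last term of $O$ therefore contributes $96\lambda^2(b_u-b_{u'})\Xi(u,u)$ to $[O_u-O_{u'}]$, up to an error $\preceq\varepsilon$. The term with $\sigma$ is $\preceq\varepsilon$ by step 3. The two main contributions cancel. Together with (4.2), this yields
$$[O_u-O_{u'}]\preceq\min\big(\varepsilon,e^{-a\rho(u)}\big).\tag{4.6}$$

*5. Conclusion.* Intersect the cells of $X$ with those of $X''$. This writes
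$$\dot w=\sum_{u\in X,\ u'\in X''}\operatorname{vol}(Q_u\cap Q_{u'})(\delta_{u'}-\delta_u)+w^\infty,$$
where only pairs with $\rho(u,u')\lesssim\varepsilon$ occur. The remainder satisfies $w_u^\infty\lesssim\varepsilon^3$ and is supported in $\{\rho(u)\ge1/\varepsilon-1\}$. By (4.2) and (4.6), the last sum in (4.1) is
$$\preceq\int\min(\varepsilon,e^{-a\rho(u)})\,du+e^{-(a-2)/\varepsilon}\lesssim\varepsilon^{1-2/a}.$$
The coefficients $\dot f_i$ have the same decomposition, without remainder. By step 3, the first sum in (4.1) is $\preceq\varepsilon$. Integration over $t$ completes the proof. ∎

**Theorem 4.4 (The bulk theory).** *Let $m>0$, and let $\lambda>0$ and $|\sigma|$ be small. As $\varepsilon\to0$, the random fields $f\mapsto\phi(f)$ converge, in finite-dimensional distributions and in all moments, to a probability measure $\mu$ on $\mathcal D'(\mathbb H)$. The limit does not depend on the samples. It is invariant under all isometries and reflection positive with respect to every mirror.*

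*Proof.* Summing Proposition 4.3 over dyadic meshes, we see that all cumulants converge, at rate $\varepsilon^\alpha$, to limits independent of the samples. By (I1) and Proposition 4.1, the moments obey Gaussian bounds with a continuous covariance. They therefore determine a measure on $\mathcal D'(\mathbb H)$, by Minlos' theorem, and convergence in distribution follows.

Let $g$ be an isometry, and let $X$ be a sample covering $B(o,2/\varepsilon)$. For small $\varepsilon$, $gX$ is also a sample, and $U^{gX}(f_1\circ g^{-1},\dots,f_n\circ g^{-1})=U^X(f_1,\dots,f_n)$ exactly. The two sides converge to cumulants of the same measure. Hence $\mu$ is invariant.

Next take a mirror through $o$. In one half of $B(o,2/\varepsilon)$, choose a maximal $\varepsilon$-separated set among the points at distance $\ge\varepsilon$ from the mirror. Take its Voronoi cells in that half, and reflect. This gives a symmetric sample. By (3.1), its Gaussian spins are the variables $\psi(\tau_u)$ plus independent noise, and no sphere meets the mirror. They are thus reflection positive. Since $V$ is the sum of a function of the spins on one side and its reflection, $\mu_X$ is reflection positive, and so is $\mu$. Invariance extends this to all mirrors. ∎

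Henceforth $G$ and $U$ refer to $\mu$, and $\ell$ and $\Gamma$ are taken at $\varepsilon=0$. By invariance and Proposition 4.1, $G$ is a radial function with
$$G\ge0,\qquad G-C\lesssim(\lambda+|\sigma|)e^{-a\rho},\qquad G-C+\sigma\,C*G\lesssim\lambda e^{-a\rho}.\tag{4.7}$$

To pass to the limit in nonlinear inequalities, we note that $U^X(u,f)\to(G*f)(u)$ locally uniformly, for every test function $f$. Indeed, by step 3, averaging $u$ over a ball of radius $\varepsilon^{\alpha/4}$ causes an error $\preceq\varepsilon^{\alpha/4}$. By Proposition 4.3, the average differs from the corresponding average for $\mu$ by $O(\varepsilon^{\alpha}\varepsilon^{-3\alpha/4})$. Also $U^X(u,f)\lesssim e^{-a\rho(u)}$.

Dominated convergence in (3.4) now gives, for $\sigma'<\sigma$,
$$0\le G_{\sigma'}-G_\sigma\le\int_{\sigma'}^\sigma G_\tau*G_\tau\,d\tau.\tag{4.8}$$
Likewise (I3) gives, for $f_i\ge0$ and $F_i=G*f_i$,
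$$U(f_1,\dots,f_4)\le-24\lambda\int F_1F_2F_3F_4+c\lambda^2\sum_{\{ij|kl\}}\int F_iF_j\,\big(\Gamma^2*(F_kF_l)\big).\tag{4.9}$$

### 4.3. The scaling dimension

Let $-\sigma_0\le\sigma\le0$ and $0<\lambda\le\lambda_0$, with $\sigma_0$ and $\lambda_0$ small.

**Proposition 4.5.** *There is an exponent $\Delta=\Delta(\lambda,\sigma)\ge a$, bounded uniformly in the parameters, with the following properties.*

1. *The function $e^{\Delta\rho}G(\rho)$ decreases to a limit $A\ge0$ as $\rho\to\infty$.*
2. *$\Delta$ is non-decreasing and Lipschitz in $\sigma$. At interior points of differentiability,*
$$A\ge\frac{\Delta-1}{\pi}\,\partial_\sigma\Delta.$$
3. *Let $J$ be a compact subinterval of $(1+\sqrt{1+m^2-\sigma_0},\ \Delta_0)$. For $\lambda$ small enough, the range of $\Delta(\lambda,\cdot)$ contains $J$.*

*Proof.* Let $k\ge0$ be a smooth radial mollifier of radius $\eta$, and put $G_k=k*G*k$. Apply reflection positivity to fields centred on a geodesic orthogonal to the mirror. It shows that the kernel $G_k(t+t')$ is positive semidefinite for $t,t'>\eta$. Being bounded, $G_k$ is completely monotone on $(2\eta,\infty)$, by the Bernstein–Widder theorem. Letting $\eta\to0$, we obtain
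$$G(\rho)=\int e^{-s\rho}\,d\varpi(s)$$
for a positive measure $\varpi$. Define $\Delta=\min\operatorname{supp}\varpi$ and $A=\varpi(\{\Delta\})$. Then (1) holds, and
$$\Delta\le\log\big(G(\rho)/G(\rho+1)\big)\qquad\text{for every }\rho>0.\tag{4.10}$$
By (4.7) and (4.10), $\Delta\ge a$ and $\Delta$ is uniformly bounded.

Monotonicity in $\sigma$ follows from (4.8). For $s\ge2$, consider the spherical transform
$$\chi_s(\sigma)=\int G_\sigma(o,q)\,z(q)^s\,dq=\frac{4\pi}{s-1}\int_0^\infty G_\sigma(\rho)\sinh\big((s-1)\rho\big)\sinh\rho\,d\rho.$$
It turns convolutions of radial functions into products. It is infinite for $s>\Delta$. For $s<\Delta$, (1) gives
$$\chi_s\le\frac{c}{\Delta-s},\qquad\lim_{s\uparrow\Delta}(\Delta-s)\chi_s=\frac{\pi A}{\Delta-1},\tag{4.11}$$
with $c$ uniform in the parameters.

We may assume $\sigma_0\sup\|G\|_{L^1}<1$. Then $H_\tau=\sum_{n\ge0}(\sigma-\tau)^nG_\sigma^{*(n+1)}$ converges in $L^1$ for $\tau\le\sigma$, and it satisfies the upper relation in (4.8) with equality. Gronwall's inequality for $\|(G_\tau-H_\tau)_+\|_{L^1}$ shows that $G_\tau\le H_\tau$. Consequently,
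$$(\sigma-\sigma')\chi_s(\sigma)<1\quad\Longrightarrow\quad\chi_s(\sigma')<\infty\quad\Longrightarrow\quad\Delta(\sigma')\ge s.\tag{4.12}$$
With (4.11), this gives $\Delta(\sigma')\ge\Delta(\sigma)-c(\sigma-\sigma')$, which is the Lipschitz bound.

If $\Delta(\sigma')<\Delta(\sigma)$, let $s\downarrow\Delta(\sigma')$ in the contrapositive of (4.12). We obtain $\chi_{\Delta(\sigma')}(\sigma)\ge(\sigma-\sigma')^{-1}$. Multiply by $\Delta(\sigma)-\Delta(\sigma')$, let $\sigma'\uparrow\sigma$ and use (4.11). This proves (2).

For (3), let $C^\sigma$ be the propagator of squared mass $m^2+\sigma$. It satisfies $C^\sigma-C+\sigma C*C^\sigma=0$. Subtracting this from (4.7) and using (2.2), we get $G-C^\sigma\lesssim\lambda e^{-a\rho}$ for small $\sigma_0$. Let $\lambda\to0$ and then $\rho\to\infty$ in (4.10). The result is
$$\limsup_{\lambda\to0}\Delta(\lambda,-\sigma_0)\le1+\sqrt{1+m^2-\sigma_0}.$$
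At $\sigma=0$, Proposition 4.1 applies with $a$ arbitrarily close to $\Delta_0$, once $\lambda$ is small. Thus $\liminf_{\lambda\to0}\Delta(\lambda,0)\ge\Delta_0$. Continuity in $\sigma$ gives (3). ∎

### 4.4. The boundary limit

For $p\in\mathbb H$, let $\Psi(p)=\phi(z^{-\Delta}k)$, where $k$ is any smooth probability density supported in $B(p,1)$. The density may vary arbitrarily with $p$.

**Theorem 4.6 (The boundary theory).** *Suppose that $A>0$. For distinct points $\xi_1,\dots,\xi_n\in\mathbb R^2$, the limit*
$$W_n(\xi_1,\dots,\xi_n)=\lim_{p_i\to\xi_i}\langle\Psi(p_1)\cdots\Psi(p_n)\rangle$$
*exists and does not depend on the densities. The functions $W_n$ are continuous, symmetric and reflection positive with respect to every line. They are bounded by the sum over pairings of products of $W_2=A|\xi_1-\xi_2|^{-2\Delta}$. For every Möbius transformation $g$ with all $g\xi_i$ finite,*
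$$W_n(g\xi_1,\dots,g\xi_n)\prod_i|g'(\xi_i)|^\Delta=W_n(\xi_1,\dots,\xi_n).$$

*Proof.* By (2.1) and Proposition 4.5(1), if $q$ and $q'$ tend to distinct boundary points $\xi$ and $\xi'$, then
$$(zz')^{-\Delta}G(q,q')\to A|\xi-\xi'|^{-2\Delta}.\tag{4.13}$$

Let $\theta$ be the inversion in a hemisphere of radius $R$ about $\xi_1$, so small that the other $\xi_i$ lie outside it. If both $q$ and $q'$ tend to $\xi_1$, the same formulas give
$$(zz')^{-\Delta}G(\theta q,q')\to AR^{-2\Delta}.$$
Hence, for two choices $\Psi,\Psi'$ of the first field, both approaching $\xi_1$, the four terms of $\langle\theta(\Psi-\Psi')\,(\Psi-\Psi')\rangle$ cancel in the limit.

Let $F$ be the product of the other fields. Reflection positivity gives
$$|\langle(\Psi-\Psi')F\rangle|^2\le\langle\theta(\Psi-\Psi')\,(\Psi-\Psi')\rangle\,\langle\theta F\,F\rangle.$$
The last factor stays bounded, by (I1) and (4.13), because the points $\xi_i$ and $\theta\xi_i$, $i\ge2$, are finite and distinct. Changing one field at a time, we obtain the Cauchy criterion for the joint limit.

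Continuity follows because the limit exists along all approaches. Symmetry, the pairing bound and reflection positivity are inherited from $\mu$. Covariance follows from the invariance of $\mu$, since $z(gq)/z(q)\to|g'(\xi)|$ as $q\to\xi$. ∎

It remains to verify the hypothesis, and to show that the interaction survives at the boundary.

**Theorem 4.7 (Existence and non-triviality).** *For every $m>0$ there are $\sigma_0,\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$. The values of $\Delta(\lambda,\sigma)$, for $-\sigma_0\le\sigma\le0$, fill an interval of positive length. Almost every point of this interval is attained at some $\sigma$ with $A>0$. Whenever $A>0$, the boundary theory is not Gaussian: its connected four-point function $W_4^c$ does not vanish identically.*

*Proof.* The first claim follows from Proposition 4.5(3). A monotone Lipschitz function maps the set where its derivative is zero or undefined to a null set. The second claim thus follows from Proposition 4.5(2).

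For the third, fix four distinct points $\xi_i$, and put $P_i(x,z)=z/(|x-\xi_i|^2+z^2)$. Let $p_i=(\xi_i,z_i)$ with $z_i\to0$, and take isometric copies of one density. Since $G\lesssim\ell e^{-\Delta\rho}$, the functions $F_i$ in (4.9) satisfy
$$F_i\lesssim z_i^{-\Delta}e^{-\Delta\rho(\cdot,p_i)}\lesssim P_i^\Delta,\qquad F_i\to AP_i^\Delta\ \text{ pointwise}.$$

We claim that
$$I_2=\sum_{\{ij|kl\}}\int(P_iP_j)^\Delta\,\big(\Gamma^2*(P_kP_l)^\Delta\big)$$
is bounded uniformly in the parameters. Let $r_{ij}$ be the distance to the geodesic joining $\xi_i$ to $\xi_j$. Then $P_iP_j=|\xi_i-\xi_j|^{-2}\cosh^{-2}r_{ij}$. Since $\int\Gamma^2e^{\rho}<\infty$, each term of $I_2$ is $\lesssim\int e^{-2\Delta r_{ij}-r_{kl}}$.

Let $t$ be the arc length coordinate of the foot point on the first geodesic. The volume element is $\lesssim e^{2r_{ij}}\,dr_{ij}\,dt$, after integration over the angle. Since the two geodesics have distinct endpoints, $r_{kl}\ge|t|-r_{ij}-c$. The integral converges because $2\Delta>4$, which proves the claim.

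Apply Fatou's lemma to the first term of (4.9), and dominated convergence to the second. This gives
$$W_4^c(\xi_1,\dots,\xi_4)\le-A^4\big(24\lambda I_1-c\lambda^2I_2\big),\qquad I_1=\int(P_1P_2P_3P_4)^\Delta.$$
Since $\Delta$ ranges over a bounded set, $I_1$ is bounded below by a positive constant. The right side is therefore negative for $\lambda\le\lambda_0$, after decreasing $\lambda_0$ by an amount which does not depend on $A$. ∎

## 5. Conclusions

Two questions seem to us worth pursuing. The first concerns the range of parameters. We expect $A>0$ for every $\sigma$, and a Simon–Lieb inequality uniform in the cutoff would prove it. Our estimates also use integrability of the propagator, that is, $\Delta>2$. The window $1<\Delta\le2$, the other boundary conditions of [9] and strong coupling are not covered.

The second concerns the regularization. Lemma 3.1 uses only a mean value property and Harnack's inequality. It is natural to ask whether sampling the exact propagator also constructs $\varphi^4_3$ on asymptotically AdS backgrounds, such as the Euclidean BTZ black hole.
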